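\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sech}{sech}

\begin{document}
\title{Singular minimizing cones with trivial topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct area minimizing hypercones with an isolated singularity that are mapped onto a hyperplane by a bi-Lipschitz homeomorphism of $\R^n$. Minimality follows from a curvature criterion in high dimension. We also prove such a criterion for the Alt--Caffarelli functional, where it determines the decay rate of the foliation constructed by De Silva, Jerison and Shahgholian.
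\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
This paper concerns the singularities of minimizers of two closely related functionals: the perimeter $P(E)$ of a set $E\subset\R^n$, and the one-phase energy of Alt and Caffarelli \cite{AC},
\[
J(u)=\int\big(|\nabla u|^2+\chi_{\{u>0\}}\big)\,dx,\qquad u\ge0 .
\]
In both problems singular points are modeled on minimizing cones. Singular cones exist exactly from dimension $8$ on for $P$ \cite{Si,BDG}, and from dimension $7$ on for $J$ \cite{DJ,JS,O}. Hardt and Simon \cite{HS} showed that each side of an area minimizing cone with an isolated singularity is foliated by dilations of a smooth minimizer. De Silva, Jerison and Shahgholian \cite{DJS} proved the corresponding theorem for $J$; see also \cite{ESV}.

In every example known to us, in either theory, the singularity has a topological cause. One of the two phases cuts out a non-contractible part of the unit sphere, and the leaves undergo a surgery as they cross the cone. On the other hand, a minimal boundary or a minimizing free boundary that is a Lipschitz graph is smooth \cite{G,C}. This leaves a basic question: \emph{must a minimizer be smooth at a point where it is topologically flat, or even bi-Lipschitz flat?}

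\subsection{Main result}
For the perimeter the answer is no, already for cones.

\begin{thm}\label{main}
There is a positive integer $q$ such that, for $n=qk+1$ and all large integers $k$, there exists an open cone $E\subset\R^n$ with the following properties:
\begin{enumerate}
\item[(i)] $\p E$ is smooth away from the origin and is not a hyperplane;
\item[(ii)] in every ball, $E$ is the unique perimeter minimizer for its boundary values;
\item[(iii)] there is a $1$-homogeneous bi-Lipschitz homeomorphism of $\R^n$, which is a diffeomorphism away from the origin and maps $E$ onto a half-space;
\item[(iv)] every leaf of the Hardt--Simon foliation, on either side of $\p E$, is diffeomorphic to $\R^{n-1}$.
\end{enumerate}
\end{thm}

In particular the link of $\p E$ is a sphere that bounds two smooth balls. The products $E\times\R^j$ give singular, bi-Lipschitz flat minimizers in all large dimensions. The integer $q$ comes from a compactness argument and is not explicit.

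The proof has two parts. We show that in high dimension a minimal cone is minimizing as soon as the curvature of its link is at most a small multiple of $n$. We then construct non-equatorial minimal spheres with curvature $O(n^{5/6})$.

The first part has a counterpart for $J$. To state it we recall some facts from \cite{DJS}. By a \emph{regular critical cone} we mean a $1$-homogeneous function $U\geq0$, not a half-space solution, such that $\Omega:=\{U>0\}\cap\Sp^{n-1}$ is a domain with smooth boundary $\Sigma$, $U$ is harmonic where it is positive, and $|\nabla U|=1$ on $\Sigma$. Let $\nu$ be the inner normal to $\Omega$, let $H=-U_{\nu\nu}$ be the mean curvature of $\Sigma$, and let $\II$ be its second fundamental form. Let $\bar v>0$ solve
\[
\Delta_{\Sp}\bar v=\lambda\bar v\quad\text{in }\Omega,\qquad \bar v_\nu+H\bar v=0\quad\text{on }\Sigma,
\]
and let $\gamma_-\le\gamma_+$ be the roots of $\gamma(n-2-\gamma)=\lambda$. If $U$ is a minimizer, \cite[Theorem 1.1]{DJS} provides global minimizers $\underline U\le U\le\bar U$, different from $U$, with analytic free boundaries. When $\gamma_-<\gamma_+$, each of them differs from $U$ at infinity, to leading order, by a nonzero multiple of either $|x|^{-\gamma_-}\bar v$ or $|x|^{-\gamma_+}\bar v$. The distance between the free boundaries decays at the same rate. Which of the two rates occurs is not determined in \cite{DJS}.

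\begin{thm}\label{onephase}
There are $\eps>0$ and $n_0$ such that the following holds for $n\ge n_0$. If $U$ is a regular critical cone in $\R^n$ with
\[
H^2+|\II|^2\le\eps^2n^2\quad\text{on }\Sigma,
\]
then $U$ is a global minimizer of $J$. Moreover $\gamma_-<\gamma_+$, and both $\bar U$ and $\underline U$ approach $U$ at the slow rate $|x|^{-\gamma_-}$.
\end{thm}

Examples are given in Remark \ref{tubes}. We have not proved the analogue of Theorem \ref{main} for $J$. Theorem \ref{onephase} reduces it to finding a critical cone of trivial topology and curvature $o(n)$. In our symmetry class that is a free boundary problem in two variables, whereas for the perimeter it is an ODE.

\subsection{Further background}
Non-equatorial embedded minimal spheres were discovered by Hsiang \cite{Hs}. Further examples are due to Tomter \cite{T}, Ferus and Karcher \cite{FK}, and Hsiang and Sterling \cite{HSt}, who showed that many such spheres span stable cones. To our knowledge, none of these cones was known to be minimizing. The reduction to a plane curve and the shooting method used below come from these works, and our spheres may coincide with some of theirs. What is new is the control of their curvature as the dimension grows, and hence minimality.

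Ilmanen and White \cite{IW} used the Hardt--Simon foliation to prove that a minimizing hypercone with an isolated singularity has density greater than $\sqrt2$, provided that one of its sides is not contractible. Theorem \ref{main} shows that this hypothesis is not automatic.

Our criterion for the perimeter is a variant of Lawlor's curvature criterion \cite{L}. We prove it with a subcalibration, as in \cite{DP}, and Howard's rolling theorem \cite{Ho} removes the need to estimate the normal radius. For $J$, minimality has been verified for particular symmetric cones in \cite{DJ,FTW,CV}. The use of families of sub- and supersolutions in Theorem \ref{onephase} goes back to \cite{DJ}, and we convert them into a calibration in the manner of \cite{ABD}.

\subsection{Organization of the paper}
Section 2 contains the curvature criterion for the perimeter and the reduction to an ODE. In Section 3 we deduce Theorem \ref{main} from a proposition on this ODE. That proposition is the core of the argument and is proved in Section 4. Theorem \ref{onephase} is proved in Section 5. Two technical lemmas are left to the Appendix.

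\section{Preliminaries}

Throughout, $N:=n-2$, $r=|x|$ and $e_r=x/|x|$. The symbols $\nabla_\Sp$ and $\Delta_\Sp$ denote the gradient and the Laplacian on $\Sp^{n-1}$.

\subsection{A curvature criterion}
The following lemma is a special case of the results in \cite{Ho}. A proof is recalled in the Appendix.

\begin{lem}\label{roll}
Let $D\subset\Sp^{n-1}$ be an open set with smooth boundary $\Sigma$. Let $k_i$ be the principal curvatures of $\Sigma$ with respect to the normal pointing into $D$. Assume that $H=\sum k_i\ge0$ and $|k_i|\tan\rho\le\frac12$ for some $0<\rho<\pi/2$. Then the distance $d$ to $\Sigma$ is smooth on $\bar D\cap\{d\le\rho\}$, and there
\begin{equation}\label{lapd}
H\le-\Delta_\Sp d\le H+2\,(N+|\II|^2)\tan d ,
\end{equation}
with $H$ and $\II$ evaluated at the nearest point of $\Sigma$.
\end{lem}

\begin{prop}\label{crit}
Let $N\ge100$, and let $D\subset\Sp^{n-1}$ be a domain whose boundary $\Sigma$ is a smooth minimal hypersurface with $|\II|\le N/10$. Let $E$ be the cone over $D$. Then $P(F;B)>P(E;B)$ for every ball $B$ and every set $F$ with $E\triangle F\Subset B$ and $|E\triangle F|>0$.
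\end{prop}

\begin{proof}
Let $d$ be the signed distance to $\Sigma$, negative in $D$. Apply Lemma \ref{roll} on both sides of $\Sigma$ with $\rho=\pi/N$. Then $d$ is smooth on $\{|d|\le\pi/N\}$, and $|\Delta_\Sp d|\le N^2|d|/20$ there. Let $\omega$ be the function $Nd/2$ truncated at $\pm\pi/2$, and define the $0$-homogeneous unit vector field
\[
\xi=\cos\omega\,\nabla_\Sp d+\sin\omega\,e_r .
\]
It is locally Lipschitz away from the origin, with $|\nabla\xi|\le C/r$, and it is the outer normal to $E$ on $\p E$.

Where $|d|>\pi/N$ we have $r\dv\xi=(N+1)\operatorname{sign}d$. Where $|d|<\pi/N$,
\[
r\dv\xi=\Big(\frac N2+1\Big)\sin\omega+\cos\omega\,\Delta_\Sp d .
\]
The first term has the sign of $d$ and absolute value at least $N^2|d|/(2\pi)$, so it dominates the second. Hence $\dv\xi<0$ a.e. in $E$ and $\dv\xi>0$ a.e. outside $E$. By the divergence theorem,
\[
P(F;B)-P(E;B)\ge\int(\chi_F-\chi_E)\dv\xi=\int_{E\triangle F}|\dv\xi|>0. \qedhere
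\]
\end{proof}

\subsection{Reduction to a plane curve}
We use isoparametric families with four principal curvatures in $\Sp^{n-2}$ \cite{M}. Such a family consists of the level sets of a function $\theta:\Sp^{n-2}\to[0,\pi/4]$ with these properties:
\begin{itemize}
\item $\theta$ and $\frac\pi4-\theta$ are the distances to two closed submanifolds, called focal, of codimensions $m_1+1$ and $m_2+1$;
\item the remaining level sets are smooth tubes around each focal submanifold, with principal curvatures $\cot(\theta+j\pi/4)$, $j=0,1,2,3$, of multiplicities $m_1,m_2,m_1,m_2$.
\end{itemize}
Thus $N=2(m_1+m_2)+1$. By \cite{FKM}, for each $m\geq1$ there is an integer $\delta(m)$ such that a family with
\begin{equation}\label{fkm}
(m_1,m_2)=(m,\;k\delta(m)-m-1),\qquad n=2k\delta(m)+1,
\end{equation}
exists for every $k$ with $m_2>0$.

The map $(t,z)\mapsto(z\sech t,\tanh t)$ identifies $\R\times\Sp^{n-2}$ with $\Sp^{n-1}$ minus two poles. The round metric becomes $\sech^2t\,(dt^2+g_{\Sp^{n-2}})$. Let $\theta_0$ be given by $\tan^22\theta_0=m_1/m_2$. In this subsection and in Sections 3 and 4, the letters $x,y$ denote the scalar variables
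\[
x=\sqrt N\,(\theta-\theta_0)\in[x_-,x_+],\qquad y=\sqrt N\,t .
\]
We call the lines $x=x_\pm$ the \emph{walls}.

A curve $\Gamma$ in the strip between the walls determines the hypersurface $\Sigma_\Gamma$ of all points $(t,z)$ whose coordinates $(x,y)$ lie on $\Gamma$. Parametrize $\Gamma$ by arclength $s$, with tangent $(\cos\alpha,\sin\alpha)$. In the product metric, the principal curvatures of $\Sigma_\Gamma$ are $\sqrt N\alpha'$ and $\sin\alpha\cot(\theta+j\pi/4)$. In the round metric they are therefore
\begin{equation}\label{curv}
\sqrt N\alpha'\cosh t+\sinh t\cos\alpha,\qquad
\cosh t\,\sin\alpha\cot\Big(\theta+\frac{j\pi}4\Big)+\sinh t\cos\alpha .
\end{equation}
Summing with multiplicities, we see that $\Sigma_\Gamma$ is minimal if and only if
\begin{equation}\label{ode}
x'=\cos\alpha,\qquad y'=\sin\alpha,\qquad \alpha'=a(x)\sin\alpha-b(y)\cos\alpha,
\end{equation}
where
\[
a(x)=\frac{2m_2\tan2\theta-2m_1\cot2\theta}{\sqrt N},\qquad b(y)=\sqrt N\tanh\frac{y}{\sqrt N}.
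\]

\begin{lem}\label{ab}
We have $a(0)=0$ and $0<b'\le1<\frac32\le a'\le6+2a^2$. The squares of the principal curvatures of a level set of $\theta$ add up to at most $Na'$. As $\min(m_1,m_2)\to\infty$, we have $x_\pm\to\pm\infty$, $a\to4x$ and $b\to y$ in $C^1_{loc}$.
\end{lem}

\begin{proof}
Differentiating,
\[
Na'=\frac{4m_1}{\sin^22\theta}+\frac{4m_2}{\cos^22\theta}\ \ge\ 2(N-1).
\]
The sum of the squared curvatures equals $Na'-(N-1)$.

Put $X=2m_2\tan2\theta$ and $Y=2m_1\cot2\theta$. Since $X-Y=\sqrt Na$ and $XY=4m_1m_2$, both $X^2$ and $Y^2$ are at most $Na^2+8m_1m_2$. Hence
\[
Na'=4(m_1+m_2)+\frac{Y^2}{m_1}+\frac{X^2}{m_2}\le6N+2Na^2 .
\]

Finally, $a'(0)=4(N-1)/N$, while $\sin2\theta_0\ge\sqrt{2m_1/N}$ and $\cos2\theta_0\ge\sqrt{2m_2/N}$. So the walls recede, and for bounded $x$ the ratios $\sin2\theta/\sin2\theta_0$ and $\cos2\theta/\cos2\theta_0$ tend to $1$.
\end{proof}

\section{The proof of Theorem \ref{main}}

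The proof relies on the following result, which is established in the next section. Constants are called universal if they do not depend on $m_1,m_2$.

\begin{prop}\label{profile}
There are universal constants $m_0,C$ such that, if $m_1,m_2\ge m_0$, then \eqref{ode} has a solution $\Gamma$ on a bounded interval $(0,L)$ with these properties:
\begin{enumerate}
\item[(a)] $0<\alpha<\pi$;
\item[(b)] $(x,\alpha)\to(x_-,0)$ as $s\to0$, and $(x,\alpha)\to(x_+,0)$ as $s\to L$;
\item[(c)] $\alpha=\pi/2$ at exactly two points, and $\alpha'\ne0$ at both;
\item[(d)] $|y|+|a(x)\sin\alpha|\le CN^{1/3}$.
\end{enumerate}
\end{prop}

Thus $\Gamma$ is an S-shaped curve that crosses the strip. We take the families \eqref{fkm} with $m=m_0$ and $k$ large, so that $q=2\delta(m_0)$. Let $\Sigma$ be the hypersurface determined by the closure of $\Gamma$.

\subsection{Smoothness and topology}
By (a), $y$ is strictly increasing along $\Gamma$, so $\Gamma$ is embedded. By (b), near each wall $\Sigma$ is a $C^1$ graph $t=\eta(\theta(z))$ over a neighborhood of a focal submanifold. The graph is minimal away from this submanifold, which has codimension at least $2$. It is therefore a weak solution of the minimal surface equation, and hence smooth.

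Consequently $\Sigma$ is a closed embedded minimal hypersurface. Moreover, near $s=0$ the functions $x(s)-x_-$ and $y(s)$ extend smoothly as an odd and an even function respectively, and likewise near $s=L$. At the two points in (c), the first curvature in \eqref{curv} is nonzero. So $\Sigma$ is not a great sphere, which gives (i).

Let $\ell$ be the increasing affine map of $[0,L]$ onto $[x_-,x_+]$. We deform $\Gamma$ in two stages, through the curves
\[
\big((1-\tau)x(s)+\tau\ell(s),\,y(s)\big)\quad\text{and then}\quad\big(\ell(s),\,(1-\tau)y(s)\big),\qquad0\le\tau\le1 .
\]
Each of these curves is regular and embedded. In the first stage this is because $y'>0$ on $(0,L)$ and the first coordinate has positive derivative at the endpoints. In the second it is because $\ell'>0$. Each curve meets the walls only at its endpoints, where its coordinates have the parities noted above.

Given such a curve $(x_\tau,y_\tau)$ and a point $z\in\Sp^{n-2}$ with $x$-coordinate $\ell(s)$, move $z$ along its normal geodesic to the level $x_\tau(s)$, and raise it to the height $y_\tau(s)$. By the parities, this defines a smooth embedding of $\Sp^{n-2}$ in $\Sp^{n-1}$, also across the focal submanifolds. We obtain a smooth isotopy from $\Sigma$ to the equator $\{t=0\}$.

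By the isotopy extension theorem, a diffeomorphism of $\Sp^{n-1}$ maps $\Sigma$ onto the equator. Let $E$ be the cone over one component of $\Sp^{n-1}\setminus\Sigma$. The $1$-homogeneous extension of the diffeomorphism gives (iii).

\subsection{Minimality}
By (d) and \eqref{ode}, we have $|\alpha'|\le CN^{1/3}$ and $|t|\le CN^{-1/6}$ on $\Gamma$. From \eqref{curv} and Lemma \ref{ab},
\[
|\II|^2\le2N\cosh^2t\,\Big((\alpha')^2+(6+2a^2)\sin^2\alpha+1\Big)\le C'N^{5/3},
\]
with $C'$ universal. For $k$ large the right side is less than $N^2/100$, and Proposition \ref{crit} gives (ii).

By \cite[Theorem 2.1]{HS}, a leaf of the foliation meets each ray on its side of $\p E$ exactly once, and transversally. It is thus a smooth radial graph over a component of $\Sp^{n-1}\setminus\Sigma$. By (iii) this component is an open ball, and (iv) follows. \qed

\section{The profile curve}

In this section we prove Proposition \ref{profile}. We always assume that $m_1,m_2\geq m_0$, with $m_0$ large enough that $|x_\pm|>7$. By the \emph{limit system} we mean \eqref{ode} with $a=4x$ and $b=y$.

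The system has two trivial solutions, the vertical line $\{x=0\}$ and the horizontal line $\{y=0\}$. The class of systems we consider is preserved by two operations:
\begin{itemize}
\item the reflection $(x,y,\alpha)\mapsto(-x,y,\pi-\alpha)$, which exchanges $m_1$ and $m_2$;
\item the reversal $(x,y,\alpha)(s)\mapsto(x,-y,\pi-\alpha)(-s)$.
\end{itemize}

An arc of a solution is \emph{rising} if $0<\alpha<\pi$ on it. A \emph{turning point} is a point where $\alpha=\pi/2$. At such a point $\alpha'=a(x)$, which is nonzero unless the solution is the vertical line. Hence, on any other rising arc, the local maxima of $x$ are positive and the local minima are negative.

Let $A(x)=\int_0^xa$. Then $A\ge\frac34x^2$, and $e^{-A}\to0$ at the walls. The quantity
\begin{equation}\label{I}
I:=e^{-A(x)}\sin\alpha\qquad\text{satisfies}\qquad I'=-e^{-A}\,b(y)\cos^2\alpha .
\end{equation}
So $I$ is nondecreasing while $y\le0$ and nonincreasing while $y\ge0$. Also $I\le1$, with equality only on the vertical line.

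We need three lemmas. The first keeps turning points away from the walls.

\begin{lem}\label{far}
Consider a rising arc along which $x$ does not change sign. If $y\ge0$ and $|x|$ decreases along the arc, or if $y\le0$ and $|x|$ increases, then $x$ varies by at most $6$. In particular, a turning point of a rising arc that lies between two zeros of $x$ has $|x|\le6$.
\end{lem}

\begin{proof}
By reflection and reversal we may assume that $y\ge0$ and that $x\le0$ is increasing. The arc is then the graph of an increasing function $y=\eta(x)$, and
\[
\frac{d\alpha}{dx}=\frac{\eta''}{1+(\eta')^2}=a\,\eta'-b(\eta)\le-\frac12\min(\eta,1).
\]
On the part where $\eta\le1$ we have $\eta''+\frac12\eta\le0$. Since $\eta$ is positive and increasing, this part has width at most $\pi/\sqrt2$, by Sturm comparison. On the part where $\eta\ge1$, the angle $\alpha\in(0,\pi/2)$ decreases at rate at least $\frac12$, so the width is at most $\pi$. Finally $\pi/\sqrt2+\pi<6$.

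For the last assertion, use the arc from the turning point to the next zero if $y\ge0$ there. Otherwise use the arc from the previous zero.
\end{proof}

\begin{lem}\label{stay}
Let $(x,y,\alpha)$ solve \eqref{ode}, or the limit system, for all $s\ge0$. Assume that $0\le\alpha\le\pi$, that $x$ stays in a compact subset of $(x_-,x_+)$, and that $x$ is eventually monotone. Then the solution is the vertical line.
\end{lem}

\begin{proof}
The function $x$ has a limit $x_\infty$, and $\int_0^\infty|\cos\alpha|<\infty$. Hence $\frac1s\int_0^s\sin\alpha\to1$, and $y\to\infty$. Since $|b(y)|\le C+s$, we also have $\frac1s\int_0^sb(y)\cos\alpha\to0$.

Averaging the equation for $\alpha'$ now gives $\alpha(s)/s\to a(x_\infty)$. As $\alpha$ is bounded, $x_\infty=0$. So $I\to1$ along a sequence $s\to\infty$. But $I\le1$, and $I$ is eventually nonincreasing. Therefore $I=1$ for large $s$.
\end{proof}

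The next lemma is where we use that there are four principal curvatures, through the coefficient $4$ in the limit system.

\begin{lem}\label{osc}
There is a universal $\eps_0>0$ such that the following holds if $m_0$ is large. Suppose that a solution other than the vertical line has $I\ge1-\eps_0$ at a point where $y=0$. Then the maximal rising arc through this point has at least three turning points.
\end{lem}

\begin{proof}
Otherwise there is a sequence of counterexamples with $\min(m_1,m_2)\to\infty$ and $I\to1$ at $y=0$. These solutions converge to the vertical line. On any bounded interval they are eventually graphs $x=f_j(y)$, with
\[
f_j''=\big(1+(f_j')^2\big)\big(b\,f_j'-a(f_j)\big).
\]
Divide by $|f_j(0)|+|f_j'(0)|$. A subsequence converges in $C^1_{loc}$ to a nonzero solution of $f''-yf'+4f=0$. Then $p=f'$ is a nonzero solution of
\[
p''-yp'+3p=0 .
\]
One solution of this equation is $p_0=y^3-3y$, which has three simple zeros. If $p$ is not a multiple of $p_0$, then $(p/p_0)'=c\,e^{y^2/2}/p_0^2$ with $c\ne0$. In that case $p/p_0$ takes all real values on each of the four components of $\{p_0\ne0\}$.

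In either case $p$ changes sign at least three times. So does $f_j'$ for large $j$, a contradiction.
\end{proof}

\noindent\textit{Proof of Proposition \ref{profile}.} We shoot from the left wall, and divide the proof into five steps.

By Lemma \ref{wall} in the Appendix, for each $h\ge0$ there is a maximal solution $\Gamma_h$ that leaves the point $(x_-,-h)$ with $\alpha=0$. It depends continuously on $h$, and $\Gamma_0$ is the horizontal line.

If $h>0$, then $I$ starts from $0$ and increases as long as $y<0$. During this time $\Gamma_h$ is rising and $x$ stays away from the walls, apart from the initial one at $s=0$. Since $y'\ge I$, the curve reaches $y=0$. Define
\[
S=\{h>0:\ \Gamma_h\text{ has a third turning point and is rising up to it}\}.
\]
Turning points are transversal, so $S$ is open. For $h\in S$, the first three turning points have $x>0$, $x<0$ and $x>0$, in this order. By Lemma \ref{far},
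\begin{equation}\label{six}
|x|\le6\quad\text{at the first two turning points of $\Gamma_h$, for all $h\in S$.}
\end{equation}

\smallskip
\textbf{Step 1: Large $h$.} All large $h$ belong to $S$.

Here $m_1,m_2$ are fixed. Suppose that $h_j\to\infty$ and $h_j\notin S$. The part of $\Gamma_{h_j}$ in $\{y\le0\}$ then has at most two turning points. By Lemma \ref{osc}, $I\le1-\eps_0$ at its endpoint on $\{y=0\}$.

By Lemma \ref{wall}, after an initial arc of bounded length we have $I\ge c>0$, with $c$ independent of $j$. So on an arc that ends on $\{y=0\}$, and whose length tends to infinity, $x$ stays in a fixed compact subset of $(x_-,x_+)$. Reverse these arcs and pass to the limit. We obtain a solution that satisfies the hypotheses of Lemma \ref{stay} and has $I\le1-\eps_0$ at $s=0$. This is impossible.

\smallskip
\textbf{Step 2: The critical value.} The number $h^*:=\inf\{h>0:(h,\infty)\subset S\}$ is positive, and $h^*\notin S$.

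Indeed, as $h\to0$ the curve $\Gamma_h$ converges to the horizontal line. It therefore passes $x=7$ before it has any turning point. By \eqref{six}, small values of $h$ are not in $S$. Since $S$ is open, $h^*\notin S$.

Let $\Gamma=\Gamma_{h^*}$, and let $(0,L)$ be its maximal interval of existence, with $L\le\infty$.

\smallskip
\textbf{Step 3: The shape of $\Gamma$.} Properties (a), (b) and (c) hold.

For $h>h^*$ let $s_3(h)$ be the third turning time of $\Gamma_h$, and let $s^*=\liminf_{h\downarrow h^*}s_3(h)$. On $(0,\min(s^*,L))$ the curve $\Gamma$ has $0\le\alpha\le\pi$. If $\alpha$ took the value $0$ or $\pi$ there, we would have $\alpha'=0$ and hence $y=0$ at that point. Then $\Gamma$ would be the horizontal line, which it is not. So $\Gamma$ is rising on this interval.

If $s^*<L$, then $\alpha(s^*)=\pi/2$, and by transversality $\Gamma$ has three turning points in $(0,s^*]$. This contradicts $h^*\notin S$. Hence all of $\Gamma$ is rising, and it has at most two turning points.

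In particular $x$ is eventually monotone. If its limit were not on a wall, we would have $L=\infty$, contrary to Lemma \ref{stay}. So $x$ tends to a wall.

If $\Gamma$ had fewer than two turning points, then for $h$ slightly larger than $h^*$ the first or the second turning point of $\Gamma_h$ would have $|x|>6$, contrary to \eqref{six}. Thus $\Gamma$ has exactly two turning points, and $|x|\le6$ at both. After the second one, $x$ increases to $x_+$.

On this last arc $I\le e^{-A}\to0$, and $e^{-A}$ is decreasing for $x>0$. Integrating \eqref{I} in $x$ gives, for $x>0$,
\[
\sin\alpha=e^{A(x)}\int_x^{x_+}e^{-A}\,b\cos\alpha\ \le\ \sqrt N\,(x_+-x).
\]
Hence $\alpha\to0$ and $L<\infty$.

\smallskip
\textbf{Step 4: The central arc.} If $m_0$ is large, the arc $\Gamma\cap\{|x|\le7\}$ has universally bounded length and contains the point where $y=0$.

This set is a single arc, because both turning points have $|x|\le6$. Suppose that the point where $y=0$ had $|x|>6$. It would then lie on the first or the last monotone arc of $\Gamma$, and the arc joining it to the nearest zero of $x$ would contradict Lemma \ref{far}. So $|x|\le6$ at this point. Moreover $I\le1-\eps_0$ there, by Lemma \ref{osc} and (c).

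Suppose that the length tends to infinity along a sequence with $\min(m_1,m_2)\to\infty$. After a reversal, if necessary, the part of the arc in $\{y\ge0\}$ has length tending to infinity. A subsequence converges to a solution of the limit system on $[0,\infty)$. This solution has $|x|\le7$ and $0\le\alpha\le\pi$, its $\cos\alpha$ changes sign at most twice, and $I(0)\le1-\eps_0$. This contradicts Lemma \ref{stay}.

Therefore $|y|+|a(x)|\le C$ on the central arc, with $C$ universal.

\smallskip
\textbf{Step 5: The two tails.} Property (d) holds where $|x|\ge7$.

By reflection and reversal it suffices to consider $x\ge7$. There $y>0$ and $0<\alpha<\pi/2$. The curvature $\kappa=\alpha'$ satisfies
\[
\kappa'=(a'-b')\sin\alpha\cos\alpha+\kappa\,(a\cos\alpha+b\sin\alpha),
\]
and the first term on the right is positive by Lemma \ref{ab}. If $\kappa\ge0$ at some point, then $\kappa>0$ from that point on. This is incompatible with $\alpha\to0$. Hence $\kappa<0$, which means that
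\[
0<a\sin\alpha<b\cos\alpha\le y,\qquad\text{and so}\qquad\frac{dy}{dx}<\frac ba\le\frac{2y}{3x}.
\]
By Step 4 it follows that $y\le Cx^{2/3}$. Since $x\le\sqrt N$, property (d) follows. \qed

\section{The one-phase problem}

In this section we prove Theorem \ref{onephase}. Points of $\R^n$ are again denoted by $x$. We write $U=r\,\sigma(x/r)$, and set
\[
M=\eps n,\qquad\mu=\sqrt\eps\,n,\qquad\gamma=\frac n{10},\qquad\beta=\frac n5 .
\]
The inequalities below hold once $\eps$ is fixed small and $n$ is then taken large.

\smallskip
\textbf{Step 1: Bounds for $U$.} The functions $|\nabla U|^2$ and $|D^2U|^2$ are subharmonic, and homogeneous of degrees $0$ and $-2$. Since $n\ge4$, their restrictions to $\Omega$ are subharmonic on the sphere. On $\Sigma$ they equal $1$ and $H^2+|\II|^2$. Hence
\[
|\nabla U|\le1\quad\text{and}\quad|D^2U|\le M\qquad\text{in }\Omega.
\]
In particular $\sigma\le1$ and $H\ge0$. Thus $D:=\Sp^{n-1}\setminus\bar\Omega$ is mean convex.

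Let $d$ be the distance to $\Sigma$. Along a minimizing geodesic from $\Sigma$ into $\Omega$ we have $\sigma'(0)=1$ and $|\sigma''|\le2M$. So $\sigma\ge d/2$ where $d\le1/(2M)$. Since $\sigma$ is superharmonic on the sphere, $\sigma\ge1/(4M)$ in the rest of $\Omega$. Consequently
\begin{equation}\label{grad}
|\nabla U|\ge1-Md\ge1-2M\sigma\qquad\text{where }0<\sigma<\frac1{4M}.
\end{equation}

\smallskip
\textbf{Step 2: Extension to the zero set.} By Lemma \ref{roll}, $d$ is smooth on $\bar D\cap\{d\le20/n\}$, and $0\le-\Delta_\Sp d\le2M$ there. Let $k(d)$ solve
\[
k''=2Mk'-\beta^2k,\qquad k(0)=0,\quad k'(0)=1,
\]
up to the first zero of $k'$, which occurs before $20/n$. Beyond that point let $k$ be constant. Since $((k')^2+\beta^2k^2)'=4M(k')^2$, we get
\begin{equation}\label{k}
0\le k'\le2,\qquad0\le k\le\frac{10}n,\qquad(k')^2+\beta^2k^2\le1+8Mk .
\end{equation}

Redefine $\sigma:=-k(d)$ in $D$. Then $\sigma\in C^{1,1}(\Sp^{n-1})$, and a.e.
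\[
|\nabla_\Sp\sigma|\le2,\qquad\Delta_\Sp\sigma\ge-n\ \text{ on }\Sp^{n-1},\qquad\Delta_\Sp\sigma\le\beta^2k\ \text{ in }D .
\]
Set $w=r\sigma$, so that $U=w^+$, and set $\psi=r^{-\gamma}e^{-\mu\sigma}$. Then
\begin{equation}\label{psi}
\frac{r^2\Delta\psi}{\psi}=-\gamma(n-2-\gamma)+\mu^2|\nabla_\Sp\sigma|^2-\mu\Delta_\Sp\sigma\le-\frac{n^2}{20}.
\end{equation}

\smallskip
\textbf{Step 3: Sub- and supersolutions.} The graphs of the functions $W_t=w+t\psi$, $t\in\R$, foliate $(\R^n\setminus\{0\})\times\R$. The leaf through a point $(x,z)$ has gradient and Laplacian
\[
p(x,z)=\nabla w+(z-w)\frac{\nabla\psi}\psi,\qquad f(x,z)=\Delta w+(z-w)\frac{\Delta\psi}\psi .
\]
We claim that, for $z>0$ and a.e. $x$,
\begin{equation}\label{signs}
\begin{aligned}
&f(x,z)>0\ \text{ if }z<U(x),&\qquad&f(x,z)<0\ \text{ if }z>U(x),\\
&|p(x,0)|>1\ \text{ if }w(x)>0,&&|p(x,0)|<1\ \text{ if }w(x)<0 .
\end{aligned}
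\end{equation}

Where $w>0$, the first line follows from \eqref{psi} and $\Delta w=0$. Where $w<0$ we have $\Delta w\le\beta^2k/r$ and $z-w>rk$, and we use \eqref{psi} and $\beta^2<n^2/20$.

For the second line, note that
\[
|p(x,0)|^2=(1+\gamma)^2\sigma^2+(1+\mu\sigma)^2|\nabla_\Sp\sigma|^2 .
\]
This exceeds $1$ if $\sigma>10/n$. If $0<\sigma\le10/n$, then by \eqref{grad},
\[
|p(x,0)|\ge(1+\mu\sigma)|\nabla U|\ge(1+\mu\sigma)(1-2M\sigma)>1 .
\]
If $\sigma=-k<0$, then $1+\gamma\le(1-\mu k)\beta$, and \eqref{k} gives
\[
|p(x,0)|^2\le(1-\mu k)^2(1+8Mk)<1 .
\]
This proves \eqref{signs}.

\smallskip
\textbf{Step 4: Minimality.} Define
\[
Q(x,z)=2\int_0^zp(x,\zeta)\,d\zeta,\qquad G(x,z)=\big(1-|p(x,0)|^2\big)\chi_{\{z>0\}}-2\int_0^zf(x,\zeta)\,d\zeta .
\]
Since $f=\dv_xp+p\cdot\p_zp$, every $u\ge0$ in $H^1(B_R)$ satisfies a.e.
\[
|\nabla u|^2+\chi_{\{u>0\}}=|\nabla u-p(x,u)|^2\chi_{\{u>0\}}+\dv\big(Q(x,u)\big)+G(x,u).
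\]
Hardy's inequality shows that all the terms are integrable and that $Q(x,u)\in W^{1,1}(B_R)$.

The first term on the right vanishes for $u=U$. The integral of the second depends only on the boundary values of $u$. By \eqref{signs}, the function $z\mapsto G(x,z)$ on $[0,\infty)$ has its minimum at $z=U(x)$. Hence $J(u)\ge J(U)$ in $B_R$ whenever $u=U$ on $\p B_R$.

\smallskip
\textbf{Step 5: The rate of decay.} By \eqref{psi}, the function $g=e^{-\mu\sigma}$ satisfies $\Delta_\Sp g<\gamma(n-2-\gamma)g$ in $\Omega$. On $\Sigma$ it satisfies $g_\nu+Hg=H-\mu<0$. Testing against $\bar v$ gives $\lambda<\gamma(n-2-\gamma)$, that is, $\gamma_-<\gamma<\gamma_+$.

Suppose that $\bar U$ approaches $U$ at the rate $r^{-\gamma_+}$. Then, for each $t>0$, we have $\bar U<W_t$ on $\overline{\{\bar U>0\}}$ outside a large ball, and also near the origin. Let $t^*$ be the infimum of the values $t>0$ for which $\bar U\le W_t$ on all of $\overline{\{\bar U>0\}}$.

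If $t^*>0$, then $W_{t^*}$ touches $\bar U$ from above at some point. By \eqref{signs}, $W_{t^*}$ is strictly superharmonic where it is positive, so this point is not in $\{\bar U>0\}$. It is not on the free boundary either, since there we would have $|\nabla W_{t^*}|<1=|\nabla\bar U|$. So $t^*=0$ and $\bar U\le U$, which is false.

For $\underline U$ we argue in the same way with the subsolutions $W_{-t}^+$, and obtain the contradiction $\underline U\ge U$. \qed

\begin{rem}\label{tubes}
The isoparametric families of Section 2 give examples in $\R^{n-1}$. Choose $x_*$ so that the tube $\{\theta<\theta_0+x_*/\sqrt N\}\subset\Sp^{n-2}$ has first Dirichlet eigenvalue $N$. The eigenfunction depends only on $\theta$, so a multiple of its $1$-homogeneous extension is a regular critical cone. Cones of this kind are studied in \cite{FTZ}.

In the scaled variable, the minimum of $\int(\phi')^2e^{-A}/\int\phi^2e^{-A}$ over functions on $(x_-,x_*)$ that vanish at $x_*$ equals $1$. If $x_*<0$, integration by parts bounds this quotient below by $a(x_*)^2/4$, so $x_*\ge-2$. For the limit weight $e^{-2x^2}$ there is a compactly supported function with quotient less than $1$, so $x_*\le C$ when $m_1,m_2$ are large. Lemma \ref{ab} then gives $H^2+|\II|^2\le CN$. By Theorem \ref{onephase}, these cones are minimizers when both multiplicities are large.
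\end{rem}

\section{Appendix}

\noindent\textit{Proof of Lemma \ref{roll}.} Since $|k_i|\tan\rho\le\frac12$, the normal exponential map is a local diffeomorphism on $\Sigma\times[0,\rho]$. The parallel hypersurface at distance $d$ has mean curvature
\[
\sum_i\tan(d+\arctan k_i)=H+\sum_i\frac{(1+k_i^2)\tan d}{1-k_i\tan d}
\]
with respect to its direction of motion. This is positive for $d>0$, and it obeys the bounds in \eqref{lapd}.

It remains to show that the map is injective. If not, there is a first distance $d_0\in(0,\rho]$ at which injectivity fails. At this distance two sheets of the parallel hypersurface touch, with opposite directions of motion, and the collars behind them are disjoint. The sum of their mean curvatures at the contact point is then at most $0$, a contradiction. \qed

\begin{lem}\label{wall}
Fix $m_1,m_2$. There is $\delta>0$ such that, for each $h\ge0$, the system \eqref{ode} has a solution which is a graph over $(x_-,x_-+\delta]$, starts at $(x_-,-h)$ with $\alpha=0$, and has $|\sin\alpha|\le\frac12$. It depends continuously on $h$, and it is the horizontal line for $h=0$. For $h\ge2$ it satisfies $I\ge c$ at $x=x_-+\delta$, with $c>0$ independent of $h$.
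\end{lem}

\begin{proof}
By \eqref{I}, we need $v=\sin\alpha$ to solve
\[
v(x)=-e^{A(x)}\int_{x_-}^xe^{-A}\,b(y)\sqrt{1-v^2},\qquad y(x)=-h+\int_{x_-}^x\frac{v}{\sqrt{1-v^2}} .
\]
The function $e^{-A}$ is increasing on $(x_-,0)$, and $b$ is bounded and Lipschitz. So for $\delta\le1$ small, independent of $h$, the right side defines a contraction on $\{v\in C([x_-,x_-+\delta]):|v|\le\frac12\}$. The contraction depends continuously on $h$, and $v=0$ is its fixed point when $h=0$.

If $h\ge2$, then $y\le-1$ on this interval. Hence $I\ge\frac12b(1)\int_{x_-}^{x_-+\delta}e^{-A}$ at its right endpoint.
\end{proof}

\end{document}
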